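\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}

\title{Poisson process convergence of the lowest eigenvalues among Poisson obstacles with applications to spectral gaps and survival probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the Lifshitz tail of the Laplacian among hard or soft Poisson obstacles at neighbouring energies and deduce that, in every dimension, the lowest eigenvalues in a large box converge to a Poisson process after an affine rescaling. This yields the limit law of the spectral gap in the Kac--Luttinger model, on the scale predicted by Sznitman, and Gumbel fluctuations for the logarithm of the quenched survival probability of Brownian motion in a Poisson potential.
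\end{abstract}

\section{Introduction and main results}

A distribution can be identified by comparing its values at neighbouring arguments, even if none of these values can be computed. For instance, the relation
\begin{equation}\label{eq:consec}
k\BP(X=k)=\lambda\BP(X=k-1),\quad k\in\N,
\end{equation}
singles out the Poisson law. Pianoforte and Schulte \cite{PS} turned an asymptotic form of \eqref{eq:consec} into a criterion for Poisson process convergence, which they verified by the Mecke formula for large empty balls in a Poisson process. We study a spectral counterpart of large empty balls, the lowest eigenvalues of the Laplacian among Poisson obstacles. Their occurrence is governed by the integrated density of states $N(E)$. The logarithmic asymptotics of $N(E)$ as $E\to0$, the Lifshitz tail, is classical \cite{DV,Nakao,SznBook}, but it is far too rough for a limit theorem. We shall determine the ratio of the values of $N$ at neighbouring energies without determining these values, and this suffices.

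Poisson limits for extreme eigenvalues are known in dimension one \cite{GMS} and for several classes of lattice potentials; see \cite{Astrauskas,BK,Koenig}. Results such as \cite{DE,Han} concern fixed energies in other models. For Poisson obstacles in dimension $d\geq2$ the problem has, to our knowledge, remained open. The strongest result we know of is due to Sznitman \cite{Szn23}. For hard spherical obstacles in a box of side length $L$, he proved that the spectral gap is at least of order $(\log L)^{-1-2/d}$, and he expected this to be its true order.

We now describe the model. Let $d\geq1$ and $\nu,a>0$, and let $\eta$ be a Poisson process on $\R^d$ with intensity $\nu$. For a bounded open set $U$ we consider the quadratic form
$$
\cE(\phi)=\int|\nabla\phi|^2+V\phi^2,\qquad V=\sum_{x\in\eta}W(\cdot-x),\qquad \phi\in\cD(U),
$$
in one of the following two situations.
\begin{itemize}
\item \emph{Soft obstacles:} $W\geq0$ is bounded, measurable, zero outside the ball $B(0,a)$ and not almost everywhere zero, and $\cD(U)=H^1_0(U)$.
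\item \emph{Hard obstacles:} $W=0$ and $\cD(U)=H_0^1\big(U\setminus\bigcup_{x\in\eta}\overline{B}(x,a)\big)$.
\end{itemize}
Functions are real-valued and extended by zero to $\R^d$. The associated operator $H_U$ has eigenvalues $\lambda_1(U)\leq\lambda_2(U)\leq\dots$, which are infinite by convention if $\cD(U)=\{0\}$. Let $n(U,E)$ be the number of eigenvalues not exceeding $E$, and put $\Lambda_L=(0,L)^d$. The integrated density of states is
\begin{equation}\label{eq:IDS}
N(E)=\lim_{L\to\infty}L^{-d}\,\BE\, n(\Lambda_L,E)=\sup_{L>0}L^{-d}\,\BE\, n(\Lambda_L,E),
\end{equation}
where the limit exists and equals the supremum by superadditivity. Let $\omega_d$ be the volume and $\lambda_*$ the principal Dirichlet eigenvalue of the unit ball, and define
$$
v(E)=\omega_d(\lambda_*/E)^{d/2},\qquad \sigma(E)=\frac{2E}{d\nu\, v(E)}.
$$
Thus $v(E)$ is the volume of the ball with principal eigenvalue $E$. We begin with a ratio limit theorem for the Lifshitz tail.

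\begin{theorem}\label{thm:ratio}
For hard and for soft obstacles and every $x\in\R$,
$$
\lim_{E\to0}\frac{N(E+x\sigma(E))}{N(E)}=e^x.
$$
\end{theorem}

For the statement on eigenvalues, put $c_0=\lambda_*(\nu\omega_d/d)^{2/d}$ and
$$
b_L=\inf\{E>0:N(E)\geq L^{-d}\},\qquad \sigma_L=\frac{2c_0}{d^2}(\log L)^{-1-2/d}.
$$
Let $\phi_{k,L}$, $k\in\N$, be orthonormal eigenfunctions for $\lambda_k(\Lambda_L)$. Let $\Gamma_1<\Gamma_2<\dots$ be the points of a unit rate Poisson process on $[0,\infty)$, and let $Y_1,Y_2,\dots$ be independent of each other and of this process and uniformly distributed on $[0,1]^d$.

\begin{theorem}\label{thm:poisson}
For hard and for soft obstacles, $b_L\sim c_0(\log L)^{-2/d}$ as $L\to\infty$, and there are random points $z_{k,L}\in\Lambda_L$ with the following properties.
\begin{itemize}
\item[(i)] For every $m\in\N$,
$$
\Big(\frac{\lambda_k(\Lambda_L)-b_L}{\sigma_L},\frac{z_{k,L}}{L}\Big)_{k\leq m}\xrightarrow{d}(\log\Gamma_k,Y_k)_{k\leq m}.
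$$
In particular, $\sum_k\delta_{(\lambda_k(\Lambda_L)-b_L)/\sigma_L}$ converges in distribution to a Poisson process on $\R$ with intensity measure $e^xdx$.
\item[(ii)] For every $k\in\N$, the integral of $\phi_{k,L}^2$ over the ball with centre $z_{k,L}$ and radius $(\log L)^{1/d}(\log\log L)^4$ tends to one in probability.
\end{itemize}
\end{theorem}

\begin{remark}
The scale $\sigma_L$ is explicit and does not depend on the obstacle. The centring $b_L$ is defined implicitly, as is the one in \cite{BK}. The proof uses dilations of $\R^d$ and does not cover Bernoulli obstacles on the lattice.
\end{remark}

The mechanism behind Theorem \ref{thm:ratio} is as follows. Let $\cA$ be the event that a cube $Q$, somewhat larger than a ball of volume $v(E)$, has an eigenvalue below $E$, and let $Q^+$ contain all points that matter for $\cA$. By the Mecke formula,
$$
\BE[\eta(Q^+)\mathbf{1}_{\cA}]-\nu|Q^+|\BP(\cA)=-\nu\int_{Q^+}\BP(\eta\in\cA,\ \eta+\delta_x\notin\cA)\,dx.
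$$
Up to the factor $\BP(\cA)$, the left-hand side is the defect in \eqref{eq:consec} for the number of points given $\cA$, summed over $k$. It also equals $\nu\frac{d}{d\nu}\BP(\cA)$. In \cite{PS} defects of this kind are shown to vanish. Here the conditional defect is asymptotically $-\nu v(E)$, since a volume $v(E)$ has to be empty. This tells us how $\BP(\cA)$ responds to a small change of $\nu$. A dilation converts such a change into a change of $E$, but it also alters the size of the obstacles. The main point is that the last effect is negligible, because the ground state spends only a vanishing fraction of its energy near the obstacles.

The idea of slightly expanding the Poisson cloud is due to Sznitman \cite{Szn23}, who used it for a one-sided deconcentration bound. A shift of the potential plays a similar role in \cite{BK}. Our coarse graining combined with the Faber--Krahn inequality follows a long tradition (see \cite{DV,SznBook,DX}), and the exponential weights go back to Agmon \cite{Agmon}.

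Section \ref{sec:appl} contains two applications. In Subsection \ref{sec:gap} we obtain the joint limit law of the lowest spectral gaps, which confirms Sznitman's prediction, and the occupation numbers of the excited states of the associated ideal Bose gas. In Subsection \ref{sec:surv} we show that the logarithm of the probability for Brownian motion to survive up to time $t$ among soft obstacles has Gumbel fluctuations on the scale $t(\log t)^{-1-2/d}$. The proofs of Theorems \ref{thm:ratio} and \ref{thm:poisson} come first.

\section{Proofs of the main results}

Constants $c,C>0$ depend only on $d,\nu,a$ and $W$, unless we say otherwise. We write $\|\cdot\|_B$ for the norm of $L^2(B)$ and omit $B=\R^d$. The energy $E$ is small, and we abbreviate
$$
R=E^{-1/2},\qquad v=v(E)\asymp R^d,\qquad\sigma=\sigma(E)\asymp R^{-d-2}.
$$
A length $T$ is \emph{admissible} if $R\log^3R\leq T\leq4R\log^3R$. All estimates as $E\to0$ are uniform in admissible $T$. We put $F_T(E)=\BP(\lambda_1(\Lambda_T)\leq E)$, so that $F_T(E)\leq T^dN(E)$ for every $T>0$ by \eqref{eq:IDS}.

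We use the following standard facts. The operator $H_U$ depends only on the points of $\eta$ within distance $a$ of $U$. For disjoint open sets $U_i\subset U$, the min-max principle and the heat kernel bound give
\begin{equation}\label{eq:count}
\sum_in(U_i,E)\leq n(U,E)\leq C|U|E^{d/2}.
\end{equation}
The Faber--Krahn inequality states that, for non-zero $f\in H^1(\R^d)$,
\begin{equation}\label{eq:FK}
\|\nabla f\|^2\geq E\,\big(v/|\{f\neq0\}|\big)^{2/d}\,\|f\|^2.
\end{equation}
For a locally finite family of Lipschitz functions with $\sum_i\chi_i^2=1$,
\begin{equation}\label{eq:IMS}
\sum_i\cE(\chi_i\phi)=\cE(\phi)+\sum_i\|\phi\nabla\chi_i\|^2.
\end{equation}
We also need one direction of \cite[Theorem 1.1]{PS}.

\begin{lemma}\label{lem:PS}
Let $\xi_n$ be point processes on a locally compact second countable Hausdorff space with a non-atomic locally finite measure $\lambda$. Let $\mathcal U$ be a ring of relatively compact sets with $\lambda$-null boundaries that contains a countable basis of the topology. Suppose that, for all open $B\in\mathcal U$ and $k\in\N$, the sequence $\xi_n(B)$ is tight and
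$$
k\BP(\xi_n(B)=k)-\lambda(B)\BP(\xi_n(B)=k-1)\to0.
$$
Then $\xi_n$ converges in distribution to a Poisson process with intensity measure $\lambda$.
\end{lemma}

Let $T$ be admissible, $Q=\Lambda_T$ and $Q^+=[-2a,T+2a]^d$. Divide $Q^+$ into congruent cubes, called \emph{cells}, of side length between $R^{1/(d+2)}$ and $2R^{1/(d+2)}$. For large $R$ there are at most $R^{d-1/4}$ cells. Let $S$ be the union of the cells that contain no point of $\eta$. We call $\eta$ \emph{spread} if no point of $\R^d$ lies in more than $\log R$ of the balls $B(x,3a)$, $x\in\eta\cap Q^+$.

\begin{lemma}\label{lem:cells}
Let $\phi\in\cD(Q)$ satisfy $\|\phi\|=1$ and $\cE(\phi)\leq E$.
\begin{itemize}
\item[a)] One has $|S\cap\{\phi\neq0\}|\geq(1-CR^{-1/4})v$.
\item[b)] If $|S|\leq(1+R^{-1/10})v$ and $\eta$ is spread, then
$$
\sum_{x\in\eta\cap Q^+}\|\phi\|^2_{B(x,3a)}\leq CR^{-1/10}E\log R.
$$
\end{itemize}
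\end{lemma}

\begin{proof}
There is a deterministic set $G\subset B(0,a)$ of positive measure such that
\begin{equation}\label{eq:G}
\|\phi\|^2_{x+G}\leq C\int W(\cdot-x)\phi^2,\quad x\in\eta.
\end{equation}
Take $G=\{W\geq c\}$ for soft and $G=B(0,a)$ for hard obstacles. Let $q$ be a cell containing some $x\in\eta$, let $q^+$ be the concentric cube with side length larger by $2a$, and let $\bar\phi$ be the mean of $\phi$ over $q^+$. We have
$$
\|\phi-\bar\phi\|^2_{q^+}\leq CR^{2/(d+2)}\|\nabla\phi\|_{q^+}^2,\qquad |G|\bar\phi^2\leq2\|\phi\|^2_{x+G}+2\|\phi-\bar\phi\|^2_{q^+}.
$$
Together with \eqref{eq:G}, this gives $\|\phi\|_q^2\leq CR\int_{q^+}(|\nabla\phi|^2+V\phi^2)$. The cubes $q^+$ have bounded overlap, whence $\|\phi\|^2_{S^c}\leq CRE=C/R$.

Now consider any $f\in H^1(\R^d)$ and any set $S'$ with
$$
|S'|\leq2v,\qquad\|f\|\geq1-R^{-1/2},\qquad\|f\|^2_{\R^d\setminus S'}\leq C/R.
$$
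Put $h^2=R^{-d-1/2}$. Then $|\{|f|>h\}|\leq|S'|+CR^{d-1/2}$, and $\|\min(|f|,h)\|^2\leq h^2|S'|+C/R\leq CR^{-1/2}$. Applying \eqref{eq:FK} to $(|f|-h)_+$ yields
\begin{equation}\label{eq:FKS}
\|\nabla f\|^2\geq(1-CR^{-1/4})\,E\,\Big(\frac{v}{|S'|+CR^{d-1/2}}\Big)^{2/d}.
\end{equation}
Part a) follows with $f=\phi$ and $S'=S\cap\{\phi\neq0\}$, since there is nothing to prove if $|S'|>2v$.

For b) we use the unitary Fourier transform. Let $f$ be the part of $\phi$ with frequencies $|\xi|\leq R^{-1/2}$. Since $\|\phi-f\|^2\leq RE=1/R$, we may apply \eqref{eq:FKS} with $S'=S$, and we obtain $\|\nabla f\|^2\geq(1-CR^{-1/10})E$. By $\cE(\phi)\leq E$,
$$
\int V\phi^2+\int_{|\xi|>R^{-1/2}}|\xi|^2|\hat\phi|^2\leq CR^{-1/10}E.
$$
Write $\phi=f_1+f_2$, where $f_1$ has the frequencies $|\xi|\leq1$ and $f_2$ the others. As $\min(|\xi|^4,1)$ is at most $|\xi|^2$, and at most $|\xi|^2/R$ for $|\xi|\leq R^{-1/2}$,
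\begin{equation}\label{eq:second}
\int V\phi^2+\|\nabla^2f_1\|^2+\|f_2\|^2\leq CR^{-1/10}E.
\end{equation}
Let $x\in\eta$ and $B=B(x,3a)$. By the Poincar\'e inequality there is an affine function $l$ with $\|\phi-l\|_B\leq C\|\nabla^2f_1\|_B+\|f_2\|_B$. All norms on the space of affine functions are equivalent, so $\|l\|_B\leq C\|l\|_{x+G}$. Hence
$$
\|\phi\|_B^2\leq C\big(\|\nabla^2f_1\|_B^2+\|f_2\|_B^2+\|\phi\|^2_{x+G}\big).
$$
Summing over $x$ and using \eqref{eq:G} and \eqref{eq:second} proves b).
\end{proof}

Let $\cA=\{\lambda_1(Q)\leq E\}$. The next lemma describes $\eta$ given $\cA$.

\begin{lemma}\label{lem:prob}
As $E\to0$, the following statements hold.
\begin{itemize}
\item[a)] $F_T(E)=\exp(-\nu v+O(R^{d-1/4}))$ and $\BE\,n(Q,E)\sim F_T(E)$.
\item[b)] With conditional probability tending to one given $\cA$, the configuration $\eta$ is spread, $|S|\leq(1+R^{-1/10})v$ and
\begin{equation}\label{eq:defect}
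\big|\eta(Q^+)-\nu|Q^+|+\nu v\big|\leq CR^{d-1/10}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
The set $S$ has at most $\exp(R^{d-1/4})$ possible values, whence
\begin{equation}\label{eq:Stail}
\BP(|S|\geq y)\leq\exp(-\nu y+R^{d-1/4}),\quad y\geq0.
\end{equation}
With Lemma \ref{lem:cells} a), this is the upper bound for $F_T(E)$. The lower bound holds because $\cA$ occurs if $\eta$ has no point within distance $a$ of a fixed ball of volume $v$ in $Q$.

If $\lambda_2(Q)\leq E$, there are two non-zero functions in $\cD(Q)$ with product zero and Rayleigh quotients at most $E$. Indeed, choose a non-negative ground state and a second eigenfunction orthogonal to it. If the latter changes sign, take its positive and negative parts, and otherwise take the two eigenfunctions. Lemma \ref{lem:cells} a) and \eqref{eq:Stail} now give $\BP(\lambda_2(Q)\leq E)\leq\exp(-2\nu v+O(R^{d-1/4}))$. By \eqref{eq:count}, this completes the proof of a).

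The bound for $|S|$ in b) follows from \eqref{eq:Stail} and a). Let $S_0$ be a fixed union of cells with $|S_0|\geq(1-CR^{-1/4})v$. By independence and the Chernoff bound for the Poisson distribution,
\begin{align*}
&\BP\big(\eta(S_0)=0,\ \big|\eta(Q^+\setminus S_0)-\nu|Q^+\setminus S_0|\big|>R^{d-1/10}\big)\\
&\qquad\leq2\exp\big(-\nu v+CR^{d-1/4}-cR^{2d-1/5}T^{-d}\big).
\end{align*}
The sum over all $S_0$ is $o(F_T(E))$, because $1/5<1/4$. Since $|S|\geq(1-CR^{-1/4})v$ on $\cA$, we obtain \eqref{eq:defect}.

Finally, adding a point to $\eta$ cannot decrease $\lambda_1(Q)$. For a ball $B$ of radius $4a$, the Mecke formula \cite[Theorem 4.1]{LP} therefore gives a one-sided version of \eqref{eq:consec},
\begin{align*}
k\BP(\eta(B)=k,\cA)&=\nu\int_B\BP(\eta(B)=k-1,\ \eta+\delta_x\in\cA)\,dx\\
&\leq\nu|B|\,\BP(\eta(B)=k-1,\cA).
\end{align*}
Thus $\BP(\eta(B)=k\mid\cA)\leq(\nu|B|)^k/k!$. Every ball of radius $3a$ that meets $Q^+$ lies in one of $O(T^d)$ fixed balls of radius $4a$. Since $T^d\sum_{k>\log R}C^k/k!\to0$, the configuration is spread with conditional probability tending to one.
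\end{proof}

For $s>0$, let $s\eta$ consist of the points $sx$, $x\in\eta$, and let $\lambda_1(sQ;s\eta)$ be the principal eigenvalue of $sQ$ when the unchanged obstacles are placed at these points.

\begin{lemma}\label{lem:dilate}
Let $\varepsilon=|s-1|\leq1/4$. If $\cA$ occurs, $\eta$ is spread and $|S|\leq(1+R^{-1/10})v$, then
$$
\lambda_1(sQ;s\eta)\leq s^{-2}E+C\varepsilon R^{-1/20}E\log R.
$$
\end{lemma}

\begin{proof}
By scaling, $\lambda_1(sQ;s\eta)=s^{-2}\lambda'$. Here $\lambda'$ is the principal eigenvalue of $Q$ for the configuration $\eta$ with the shape $W_s=s^2W(s\,\cdot)$ or with the radius $a/s$, respectively. Only points of $\eta\cap Q^+$ matter, and all sums below run over them. Let $\phi\geq0$ be a normalized ground state for $\lambda=\lambda_1(Q)$. By Lemma \ref{lem:cells} b),
$$
m:=\sum_x\|\phi\|^2_{B(x,3a)}\leq CR^{-1/10}E\log R.
$$
It suffices to show $\lambda'\leq\lambda+C\varepsilon(m+\sqrt{mE\log R})$.

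For soft obstacles,
$$
\int W_s(z)\phi^2(x+z)\,dz=s^{2-d}\int W(z)\phi^2(x+z/s)\,dz.
$$
Integrating the derivative of $u\mapsto\phi^2(x+uz)$ from $1$ to $1/s$, we see that this differs from $\int W(z)\phi^2(x+z)\,dz$ by at most $C\varepsilon\int_{B(x,3a)}(\phi^2+\phi|\nabla\phi|)$. The claim follows by using $\phi$ as a test function, summing over $x$ and applying the Cauchy--Schwarz inequality.

For hard obstacles we may assume $s<1$, so that $a/s<a(1+2\varepsilon)$. The extension of $\phi$ by zero satisfies $-\Delta\phi\leq\lambda\phi$ weakly on $\R^d$. By the local boundedness of subsolutions \cite[Theorem 8.17]{GT}, we have $\phi\leq M_x:=C\|\phi\|_{B(x,3a)}$ on $B(x,5a/2)$. Let $w$ solve $-\Delta w=1$ in $\{a<|z|<2a\}$, with the values $0$ on the inner and $1$ on the outer sphere. Since $\phi$ vanishes on $B(x,a)$ and $\lambda\leq1$, the maximum principle gives $\phi\leq M_xw(\cdot-x)$ in the annulus around $x$. Hence $\phi\leq C_1\varepsilon M_x$ on $B(x,a(1+2\varepsilon))$ for a constant $C_1$.

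Fix a smooth $\chi\geq0$ that equals one on $B(0,2a)$ and vanishes outside $B(0,3a)$, and put
$$
g=C_1\varepsilon\sum_xM_x\chi(\cdot-x),\qquad\psi=(\phi-g)_+.
$$
As $\eta$ is spread, $\|g\|_{H^1}\leq C\varepsilon\sqrt{m\log R}$. The function $\psi$ belongs to $\cD(Q)$ and vanishes in a neighbourhood of the enlarged obstacles, so it is a test function for $\lambda'$. The eigenvalue equation yields
$$
\|\nabla\psi\|^2=\int\nabla\psi\cdot(\nabla\phi-\nabla g)\leq\lambda+\|\nabla g\|\|\nabla\psi\|.
$$
Thus $\|\nabla\psi\|\leq\sqrt\lambda+\|\nabla g\|$, while $\|\psi\|\geq1-\|g\|$. It follows that $\sqrt{\lambda'}\leq\sqrt\lambda+C\|g\|_{H^1}$, which proves the claim.
\end{proof}

We can now compare neighbouring energies in finite volume.

\begin{proposition}\label{prop:ratio}
For fixed real numbers $x<y$, as $E\to0$,
$$
N(E+y\sigma)\geq(e^x-o(1))\,T^{-d}F_T(E).
$$
\end{proposition}

\begin{proof}
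Put $u=-x/(\nu v)$ and $s=e^{u/d}$. Then $s-1=O(R^{-d})$ and $s^{-2}E=E+x\sigma+o(\sigma)$. Let $\cA'\subset\cA$ be the event on which the three properties in Lemma \ref{lem:prob} b) hold. By Lemma \ref{lem:dilate}, $\lambda_1(sQ;s\eta)\leq E+y\sigma$ on $\cA'$ for small $E$.

If $\eta$ had intensity $\nu e^u$, then $s\eta$ would have intensity $\nu$. On $Q^+$, the law of the Poisson process with intensity $\nu e^u$ has the density
$$
Z=\exp\big(u\eta(Q^+)-(e^u-1)\nu|Q^+|\big)
$$
with respect to the law of $\eta$. By \eqref{eq:defect} and $u^2|Q^+|\to0$, we have $Z=e^{-u\nu v+o(1)}=e^{x+o(1)}$ uniformly on $\cA'$. Consequently,
$$
(sT)^dN(E+y\sigma)\geq F_{sT}(E+y\sigma)\geq\BE[Z\mathbf{1}_{\cA'}]=(e^x+o(1))F_T(E).\qedhere
$$
\end{proof}

The next result shows that cubes of admissible size capture almost all of $N(E)$.

\begin{proposition}\label{prop:local}
As $E\to0$, $N(E-R^{-d-3})\leq(1+o(1))\,T^{-d}F_T(E)$.
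\end{proposition}

\begin{proof}
Put $g=E/(6d)$ and $\rho=R\log^2R$. The open cubes of side length $2KR$ with centres in $KR\Z^d$ are called \emph{blocks}. We fix $K=K(d)$ so large that there are smooth functions $\chi_P$, compactly supported in the blocks $P$, with $\sum_P\chi_P^2=1$ and $\sum_P|\nabla\chi_P|^2\leq g$. A block $P$ is \emph{deep} if $\lambda_1(P)\leq E+3g$. Since $v(E+3g)\geq e^{-1/4}v$, Lemma \ref{lem:prob} a) and domain monotonicity show that a block is deep with probability at most $e^{-3\nu v/4}$.

Let $\Lambda=\Lambda_{jT}$ with $j\in\N$, and let $D$ be the union of the deep blocks that meet $\Lambda$. By \eqref{eq:IMS},
\begin{equation}\label{eq:coercive}
\cE(f)\geq(E+2g)\|f\|^2-2E\|f\|_D^2,\quad f\in\cD(\Lambda).
\end{equation}
Let $X$ be the span of the eigenfunctions of $H_\Lambda$ with eigenvalues at most $E-R^{-d-3}$, and assume $X\neq\{0\}$. Then $D\neq\emptyset$ by \eqref{eq:coercive}. Put $w=\exp(\sqrt g\min(\dist(\cdot,D),\rho))$, and let $\psi$ maximize $\|w\psi\|$ among the unit vectors of $X$. Then $\langle w^2\psi,f\rangle=\|w\psi\|^2\langle\psi,f\rangle$ for all $f\in X$. The choice $f=H_\Lambda\psi$ gives
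$$
\cE(w\psi)=\langle w^2\psi,H_\Lambda\psi\rangle+\|\psi\nabla w\|^2\leq(E+g)\|w\psi\|^2.
$$
Since $w=1$ on $D$, comparison with \eqref{eq:coercive} yields $\|w\psi\|^2\leq2E/g=12d$. Therefore every unit vector $f\in X$ satisfies
$$
\int_{\{\dist(\cdot,D)\geq\rho\}}f^2\leq\vartheta:=12d\,e^{-2\sqrt g\rho}\leq Ce^{-c\log^2R}.
$$
Choose Lipschitz functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_1|^2+|\nabla\chi_2|^2\leq1$ such that $\chi_1=1$ where $\dist(\cdot,D)\leq\rho$ and $\chi_1=0$ where $\dist(\cdot,D)\geq2\rho$. Then $\|\chi_1f\|^2\geq1-\vartheta$, and \eqref{eq:IMS} gives $\cE(\chi_1f)\leq E-R^{-d-3}+\vartheta\leq E\|\chi_1f\|^2$. By the min-max principle,
\begin{equation}\label{eq:components}
n(\Lambda,E-R^{-d-3})\leq\sum_Un(U,E),
\end{equation}
where $U$ runs over the connected components of $\{\dist(\cdot,D)<3\rho\}$. This is trivially true if $X=\{0\}$. We split the components into three classes.

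First consider those of diameter larger than $7\rho$. Let $P$ be a deep block in such a component. Not all deep blocks of the component are within distance $2a$ of $P$, and any two are joined by a chain of deep blocks with steps shorter than $6\rho$. So there is a deep block whose distance from $P$ lies in $(2a,7\rho]$. Blocks at such a distance are deep independently of each other. The expected total volume of these components is thus at most $C|\Lambda|\rho^{2d}e^{-3\nu v/2}$. By \eqref{eq:count} and Lemma \ref{lem:prob} a), their expected contribution to \eqref{eq:components} is $o(j^dF_T(E))$.

Next divide $\Lambda$ into $j^d$ open tiles of side length $T$. By \eqref{eq:count}, the components contained in a tile contribute at most $j^d\BE\,n(Q,E)$ in expectation.

Each remaining component has diameter at most $7\rho$ and meets the boundary of a tile. It therefore lies in one of at most $Cj^d(T/\rho)^{d-1}$ deterministic cubes of side length $16\rho$. For such a cube $Q'$, \eqref{eq:count} gives $\BE\,n(Q',E)\leq C(\rho/T)^d\BE\,n(Q,E)$. The expected contribution of this class is at most $Cj^d(\rho/T)\BE\,n(Q,E)$.

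Since $\rho/T\to0$ and $\BE\,n(Q,E)\sim F_T(E)$, we have shown that
$$
\BE\,n(\Lambda,E-R^{-d-3})\leq(1+o(1))j^dF_T(E)
$$
uniformly in $j$. Dividing by $(jT)^d$ and letting $j\to\infty$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ratio}]
Propositions \ref{prop:ratio} and \ref{prop:local} give, for $x<y$,
$$
N(E+y\sigma(E))\geq(e^x-o(1))N(E-R^{-d-3}).
$$
Note that $R^{-d-3}=o(\sigma)$ and that $\sigma(E')\sim\sigma(E)$ if $E'=E+O(\sigma)$. We apply the last inequality at the energy $E+2R^{-d-3}$ and use the monotonicity of $N$. This yields
\begin{equation}\label{eq:liminf}
\liminf_{E\to0}\frac{N(E+x\sigma(E))}{N(E)}\geq e^x\quad\text{for all }x\in\R.
\end{equation}
Now let $E'=E+x\sigma(E)$ and $\varepsilon>0$. For small $E$ we have $E\geq E'-(x+\varepsilon)\sigma(E')$, so \eqref{eq:liminf} shows $\liminf N(E)/N(E')\geq e^{-x-\varepsilon}$. Letting $\varepsilon\to0$ gives the matching upper bound.
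\end{proof}

Theorem \ref{thm:ratio}, Proposition \ref{prop:local} and Lemma \ref{lem:prob} a) imply
\begin{equation}\label{eq:FN}
F_T(E)\sim T^dN(E)\quad\text{and}\quad\log N(E)\sim-\nu v(E)\quad\text{as }E\to0.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:poisson}]
Let $E=b_L$, which is positive and tends to zero. For $\varepsilon>0$ we have $N(E-\varepsilon\sigma)<L^{-d}\leq N(E+\varepsilon\sigma)$, so that $L^dN(b_L)\to1$ by Theorem \ref{thm:ratio}. By \eqref{eq:FN}, $\nu v(b_L)\sim d\log L$. Hence $b_L\sim c_0(\log L)^{-2/d}$ and $\sigma(b_L)\sim\sigma_L$.

Divide $\Lambda_L$ into $j^d$ congruent cubes of side length $T+3a$ with $T\sim2R\log^3R$. Let $z_i$ be their centres, $Q_i$ the concentric open cubes of side length $T$, and $\mu_i=\lambda_1(Q_i)$. The $\mu_i$ are independent and identically distributed. Theorem \ref{thm:ratio} and \eqref{eq:FN} give
\begin{equation}\label{eq:onecube}
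j^d\,\BP(\mu_i\leq b_L+x\sigma_L)\to e^x,\quad x\in\R.
\end{equation}
Let $\xi_L$ be the point process on $[0,\infty)\times[0,1]^d$ with the points $(e^{(\mu_i-b_L)/\sigma_L},z_i/L)$, $\mu_i<\infty$. Let $B$ be a finite union of bounded products of intervals. Then $\xi_L(B)=\sum_iI_i$ with independent indicators. By \eqref{eq:onecube}, their means satisfy $\max_ip_i\to0$ and $\sum_ip_i\to|B|$. In particular, $\xi_L(B)$ is tight. Moreover,
$$
k\BP(\xi_L(B)=k)=\sum_ip_i\,\BP(\xi_L(B)-I_i=k-1)=|B|\,\BP(\xi_L(B)=k-1)+o(1),
$$
because dropping $I_i$ changes the probability by at most $p_i$. By Lemma \ref{lem:PS}, $\xi_L$ converges to a Poisson process with Lebesgue intensity. Order the cubes so that $\mu_{(1)}\leq\mu_{(2)}\leq\dots$, and put $z_{k,L}=z_{(k)}$. Then (i) holds with $\mu_{(k)}$ in place of $\lambda_k=\lambda_k(\Lambda_L)$.

For fixed $x$, the difference
$$
n(\Lambda_L,b_L+x\sigma_L)-\#\{i:\mu_i\leq b_L+x\sigma_L\}
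$$
is a non-negative integer by \eqref{eq:count}. By \eqref{eq:IDS} and \eqref{eq:onecube}, its mean is at most $L^dN(b_L+x\sigma_L)-e^x+o(1)$, which tends to zero. So the two counting functions agree at any finite set of values of $x$ with probability tending to one. Using a fine grid of such values and the tightness of $(\mu_{(k)}-b_L)/\sigma_L$, we obtain
\begin{equation}\label{eq:close}
0\leq(\mu_{(k)}-\lambda_k)/\sigma_L\to0\quad\text{in probability}.
\end{equation}
This proves (i).

For (ii), let $\psi_k$ be a normalized ground state of $Q_{(k)}$ and $c_{ki}=\langle\psi_k,\phi_{i,L}\rangle$. We show by induction that $c_{kk}^2\to1$ in probability. Since $\psi_k$ is orthogonal to $\psi_i$ for $i<k$, the induction hypothesis gives $c_{ki}\to0$ for $i<k$. From $\mu_{(k)}=\sum_i\lambda_ic_{ki}^2$ we deduce
$$
(\lambda_{k+1}-\lambda_k)\sum_{i>k}c_{ki}^2\leq\mu_{(k)}-\lambda_k+(\lambda_k-\lambda_1)\sum_{i<k}c_{ki}^2.
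$$
By (i) and \eqref{eq:close}, the right-hand side is $o(\sigma_L)$ in probability, while $\sigma_L/(\lambda_{k+1}-\lambda_k)$ is tight. Hence $c_{kk}^2\to1$. As $\psi_k$ vanishes outside $Q_{(k)}$ and $T\asymp(\log L)^{1/d}(\log\log L)^3$, this proves (ii).
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Spectral gaps in the Kac--Luttinger model}\label{sec:gap}

Kac and Luttinger \cite{KL} considered an ideal Bose gas among hard Poisson obstacles. Whether the condensate occupies only the ground state depends on the gap above the lowest eigenvalue \cite{KPS}. For $d\geq2$ it was shown in \cite{Szn23} that the probability of a gap smaller than $\varepsilon(\log L)^{-1-2/d}$ vanishes as first $L\to\infty$ and then $\varepsilon\to0$. The following corollary supplies the matching upper bound and the limit law, for hard and for soft obstacles.

\begin{corollary}\label{cor:gap}
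For $x\in\R$, one has $\BP(\lambda_1(\Lambda_L)>b_L+x\sigma_L)\to\exp(-e^x)$. For every $m\in\N$, the random variables
$$
\frac{k\,d^2}{2c_0}(\log L)^{1+2/d}\big(\lambda_{k+1}(\Lambda_L)-\lambda_k(\Lambda_L)\big),\quad k=1,\dots,m,
$$
converge jointly in distribution to independent standard exponential random variables.
\end{corollary}

\begin{proof}
The ratios $\Gamma_k/\Gamma_{k+1}$, $k\in\N$, are independent with distribution functions $u\mapsto u^k$ on $[0,1]$. Both claims thus follow from Theorem \ref{thm:poisson} (i).
\end{proof}

At inverse temperature $\beta>0$ and with a possibly random chemical potential $\mu<\lambda_1(\Lambda_L)$, the mean occupation number of the $k$-th state is $n_k=(e^{\beta(\lambda_k(\Lambda_L)-\mu)}-1)^{-1}$. Above the critical density, $n_1$ is of order $L^d$ in the Kac--Luttinger model \cite{KPS,Szn23}, so the next result applies there.

\begin{corollary}
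If $\sigma_Ln_1\to\infty$ in probability, then $\beta\sigma_Ln_k\xrightarrow{d}1/\log(\Gamma_k/\Gamma_1)$ for every $k\geq2$.
\end{corollary}

\begin{proof}
We have $\beta(\lambda_1(\Lambda_L)-\mu)=\log(1+1/n_1)=o(\sigma_L)$ in probability. Hence $(\lambda_k(\Lambda_L)-\mu)/\sigma_L\xrightarrow{d}\log(\Gamma_k/\Gamma_1)$, which gives the claim.
\end{proof}

\subsection{Survival of Brownian motion among soft obstacles}\label{sec:surv}

A Brownian particle that is killed at rate $V$ survives best by travelling to a distant region with a low eigenvalue and staying there. Theorem \ref{thm:poisson} describes these regions precisely enough to balance their eigenvalues against the cost of the journey.

Throughout this subsection the obstacles are soft. Let $(X_s)$ be Brownian motion with generator $\Delta$, and write $\sE_y$ for its expectation when $X_0=y$. Put
$$
A_s=\int_0^sV(X_u)\,du,\qquad u(t,y)=\sE_y[e^{-A_t}],\qquad h_x(y)=\sE_y[e^{-A_{\tau_x}};\tau_x<\infty],
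$$
where $\tau_x$ is the entrance time of $\overline B(x,1)$. Sznitman's shape theorem (\cite{Szn94}, see also \cite[Chapter 5]{SznBook}) states that there is a deterministic norm $\alpha$ on $\R^d$ such that, almost surely,
\begin{equation}\label{eq:shape}
-\log h_x(0)=\alpha(x)+o(|x|)\quad\text{as }|x|\to\infty.
\end{equation}

\begin{theorem}\label{thm:surv}
Let $r=r_t=t\sigma_t=2c_0d^{-2}\,t(\log t)^{-1-2/d}$. For every $x\in\R$,
$$
\lim_{t\to\infty}\BP\big(-\log u(t,0)>tb_r+xr\big)=\exp\Big(-e^x\int_{\R^d}e^{-\alpha(y)}dy\Big).
$$
\end{theorem}

The leading order $-\log u(t,0)\sim c_0t(\log t)^{-2/d}$ is due to Sznitman. We refer to \cite[Chapters 4 and 6]{SznBook} for this and for the pinning of the path, and to \cite{Szn97} for bounds on fluctuations. For Bernoulli obstacles on the lattice, localization of the path was proved in \cite{DX}. Limit laws of the above type were obtained in \cite{BKS} for lattice potentials with doubly exponential tails, and we follow the strategy of these works of ranking the regions by their eigenvalues.

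We write $b=b_r$, $\ell=\log t$ and $\Lambda_*=(-t,t)^d$, and $\zeta_U$ denotes the exit time from $U$. Let $U\subset\Lambda_*$ be open and let $\lambda\in[0,1]$ satisfy $\lambda+1/t\leq\lambda_1(U)$. For large $t$, all $y$, all $s\geq0$ and all stopping times $\kappa\leq\zeta_U$,
\begin{equation}\label{eq:moments}
\sE_y[e^{-A_s};s<\zeta_U]\leq Ct^{d/2}e^{-(\lambda+1/t)s},\qquad\sE_y[e^{\lambda\kappa-A_\kappa}]\leq t^{d+1}.
\end{equation}
The first bound follows from the Feynman--Kac formula and the boundedness of the heat semigroup at time one from $L^2$ to $L^\infty$. The second follows from the first by summing over the integer part of $\kappa$.

By a union bound, $V\leq\ell$ on $2\Lambda_*$ with probability tending to one, and we work on this event. For $x,y,z\in\frac32\Lambda_*$ we then have
\begin{equation}\label{eq:harnack}
h_x(y)\geq e^{-C\ell(1+|y-z|)}h_x(z).
\end{equation}
Indeed, the strong Markov property gives
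\begin{equation}\label{eq:super}
h_x(y)\geq\sE_y[e^{-A_\kappa}h_x(X_\kappa)]
\end{equation}
for every finite stopping time $\kappa$. The choice $\kappa=1$ shows $h_x(y)\geq e^{-C\ell}\int_{B(y,4)}h_x$. For $|y-z|\leq1$ this integral is at least $c\,h_x(z)$, because $h_x$ is at most one, equals one on $\overline B(x,1)$ and is subharmonic elsewhere. Iteration gives \eqref{eq:harnack}.

The following lemma says that the cost of the journey and the spectral cost add up.

\begin{lemma}\label{lem:cross}
Fix $\theta\in(0,1)$. With probability tending to one,
$$
\sE_0[e^{-A_t};\tau_x\leq t<\zeta_\Omega]\leq e^{-\lambda t+\sqrt t}\,h_x(0)^{1-\theta}
$$
holds for all open $\Omega\subset\Lambda_*$, all $x\in\overline{\Lambda_*}$ and all $\lambda\in[0,2b]$ with $\lambda+1/t\leq\lambda_1(\Omega)$.
\end{lemma}

\begin{proof}
Here constants may depend on $\theta$. Put $\lambda'=2b/\theta$ and take the blocks from the proof of Proposition \ref{prop:local} with $E=b$. Their side length is $O(\ell)$. Call a block $P$ \emph{bad} if $\lambda_1(P)\leq5\lambda'$, and let $D$ be the union of the closures of the bad blocks that meet $\Lambda_*$. By \eqref{eq:IMS}, $\lambda_1(U)\geq4\lambda'$ for every open $U\subset\Lambda_*\setminus D$.

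By Lemma \ref{lem:prob} a), a block is bad with probability at most $t^{-c}$. Fix an integer $n>d/c$ and put $\ell_i=\ell^{4i}$. By a union bound, with probability tending to one there are no $n$ bad blocks meeting $\Lambda_*$ whose mutual distances all lie in $(2a,3\ell_{2n+1}]$. On this event, for every $y\in\Lambda_*$ there is an $i\in\{2,4,\dots,2n\}$ with
\begin{equation}\label{eq:annulus}
D\cap\{z:\ell_i<|z-y|<\ell_{i+1}\}=\emptyset.
\end{equation}

Write $h=h_x$ and $D'=D\cup\overline B(x,1)$, and define
$$
f(y)=\sE_y[e^{\lambda\tau_x-A_{\tau_x}};\tau_x<\zeta_\Omega],\qquad M=\sup_{D'\cap\Omega}f/h^{1-\theta},
$$
with $\sup\emptyset=0$. Then $f=0$ outside $\Omega$, $f\leq t^{d+1}$ by \eqref{eq:moments}, and $M<\infty$ by \eqref{eq:harnack}. Let $\kappa$ be the exit time from $\Omega\setminus D'$, so that $f(z)=\sE_z[e^{\lambda\kappa-A_\kappa}f(X_\kappa)]$. For $s\geq0$, the Cauchy--Schwarz inequality and \eqref{eq:moments} give
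\begin{align}
\sE_z[e^{\lambda'\kappa-A_\kappa};|X_\kappa-z|\geq s]&\leq\sE_z[e^{3\lambda'\kappa-A_\kappa}]^{1/2}\,\sE_z[e^{-\lambda'\kappa};|X_\kappa-z|\geq s]^{1/2}\notag\\
&\leq t^{d+1}e^{-cs/\ell}.\label{eq:decay}
\end{align}
Here we used $\sqrt{\lambda'}\geq c/\ell$ and the bound $2d\exp(-s\sqrt{\lambda'/d})$ for the Laplace transform at $\lambda'$ of the exit time from a ball of radius $s$. Since $\lambda/\theta\leq\lambda'$, H\"older's inequality, \eqref{eq:super} and \eqref{eq:decay} yield
\begin{equation}\label{eq:holder}
\sE_z[e^{\lambda\kappa-A_\kappa}f(X_\kappa);|X_\kappa-z|\geq s]\leq Mh(z)^{1-\theta}t^{d+1}e^{-cs/\ell}.
\end{equation}

We claim that $M\leq\exp(t^{1/3})$. Let $y\in D'\cap\Omega$. If $|y-x|\leq2\ell_{2n+1}$, then $f(y)/h(y)^{1-\theta}\leq\exp(t^{1/3})$ by \eqref{eq:harnack} and $h(x)=1$. Otherwise choose $i$ as in \eqref{eq:annulus}, and let $m$ be the supremum of $f$ on $\overline B(y,\ell_i)$. Stopping at the exit from $\Omega\cap B(y,2\ell_i)$ and using \eqref{eq:moments}, we get
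$$
m\leq t^{d+1}\sup_{|z-y|=2\ell_i}f(z).
$$
For a start at such a point $z$, one has $f(X_\kappa)=0$ or $X_\kappa\in\overline B(y,\ell_i)$ or $|X_\kappa-z|\geq\ell_{i+1}/2$. Thus \eqref{eq:decay}, \eqref{eq:holder} and \eqref{eq:harnack} lead to
$$
m\leq t^{2d+2}\Big(m\,e^{-c\ell_i/\ell}+Mh(y)^{1-\theta}e^{C\ell\ell_i-c\ell^3\ell_i}\Big)\leq\frac m2+\frac M4h(y)^{1-\theta}
$$
for large $t$. Hence $f(y)/h(y)^{1-\theta}\leq M/2$ in this case, and the claim follows.

By \eqref{eq:holder} with $s=0$, we have $f(0)\leq t^{d+1}\exp(t^{1/3})h(0)^{1-\theta}$. By the strong Markov property at $\tau_x$ and \eqref{eq:moments}, the expectation in the lemma is at most $Ct^{d/2}e^{-\lambda t}f(0)$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surv}]
Fix $J\geq1$ and let $\Lambda=(-Jr,Jr)^d$. Let $Q_i$, $z_i$, $\mu_i$ and $T$ be as in the proof of Theorem \ref{thm:poisson} for this box. Since $\sigma_r\sim\sigma_t$, Theorem \ref{thm:ratio} and \eqref{eq:FN} give $b_{2Jr}=b+O(\sigma_t)$ and $\BP(\mu_i\leq b+x\sigma_t)\sim e^x(T/r)^d$, locally uniformly in $x$. By independence, the random variable
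$$
\Psi_J=\min_i\big((\mu_i-b)/\sigma_t+\alpha(z_i/r)\big)=\min_i\big(t\mu_i+\alpha(z_i)-tb\big)/r
$$
satisfies
\begin{equation}\label{eq:Psi}
\BP(\Psi_J>x)\to\exp\Big(-e^x\int_{[-J,J]^d}e^{-\alpha(y)}dy\Big).
\end{equation}
Below, $o(r)$ is meant in probability, for fixed $J$. By \eqref{eq:shape} and \eqref{eq:harnack}, $-\log h_z(0)=\alpha(z)+o(r)$ uniformly in $z\in\overline\Lambda$.

We start with a lower bound for $u(t,0)$. Let $i$ attain the minimum in $\Psi_J$ and let $\psi\geq0$ be the normalized ground state of $Q_i$. With probability tending to one, $\mu_i\leq1$, and then $\psi\leq C$ by the heat kernel bound. Hence
$$
\int_{Q_i}u(t,w)\,dw\geq c\langle\psi,e^{-tH_{Q_i}}\psi\rangle=ce^{-t\mu_i}.
$$
For $y\in\overline B(z_i,1)$, the Markov property at time one and $V\leq\ell$ give
$$
u(t,y)\geq u(t+1,y)\geq e^{-C(T^2+\ell)}\int_{Q_i}u(t,w)\,dw.
$$
Since $u(t,0)\geq h_{z_i}(0)\inf_{\overline B(z_i,1)}u(t,\cdot)$, we obtain
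\begin{equation}\label{eq:lower}
u(t,0)\geq\exp(-tb-r\Psi_J+o(r)).
\end{equation}

Next we consider the paths that stay in $\Lambda$ up to time $t$. Put $\Omega_k=\Lambda\setminus\bigcup_{i<k}\overline{Q}_{(i)}$. By \eqref{eq:count}, $\lambda_k(\Lambda)\leq\max(\mu_{(k-1)},\lambda_1(\Omega_k))$ for $k\geq2$. By Theorem \ref{thm:poisson} and \eqref{eq:close}, $\mu_{(k-1)}<\lambda_k(\Lambda)$ with probability tending to one. Thus, for every fixed $k\geq1$,
$$
t\lambda_1(\Omega_k)\geq t\lambda_k(\Lambda)=t\mu_{(k)}+o(r)
$$
with probability tending to one. Fix $m\in\N$. By \eqref{eq:moments}, the paths that stay in $\Omega_{m+1}$ contribute at most $\exp(-t\mu_{(m+1)}+o(r))$ to $u(t,0)$. For any other path there is a $k\leq m$ such that it stays in $\Omega_k$ and visits $\overline Q_{(k)}$. Cover this cube by $O(T^d)$ unit balls and apply Lemma \ref{lem:cross} with $\lambda=\lambda_k(\Lambda)-1/t$. For given $k$, these paths contribute at most
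$$
\exp\big(-t\mu_{(k)}-(1-\theta)\alpha(z_{(k)})+o(r)\big).
$$
Here $\theta>0$ is arbitrary and $\alpha(z_{(k)})\leq CJr$. Moreover, $(\mu_{(m+1)}-b)/\sigma_t$ converges in distribution to $\log\Gamma_{m+1}-d\log(2J)$, which tends to infinity as $m\to\infty$. Therefore
\begin{equation}\label{eq:inside}
\sE_0[e^{-A_t};t<\zeta_\Lambda]\leq\exp(-tb-r\Psi_J+o(r)).
\end{equation}

It remains to treat the paths that leave $\Lambda$. By Theorem \ref{thm:ratio}, $N(E-\sigma(E))\leq e^{-1/2}N(E)$ for all small $E$. As $\sigma(E)$ is increasing, iteration gives $N(b-y\sigma_t)\leq Ce^{-y/3}r^{-d}$ for all $y\geq0$ and large $t$. Let $\Lambda^j=2^j\Lambda\cap\Lambda_*$ for $0\leq j\leq j_0$, where $j_0=O(\log\ell)$ is the first index with $\Lambda^{j}=\Lambda_*$. By \eqref{eq:IDS},
$$
\BP\big(\lambda_1(\Lambda^j)\leq b-j\sqrt J\sigma_t\text{ for some }1\leq j\leq j_0\big)\leq C\sum_{j\geq1}(2^{j+1}J)^de^{-j\sqrt J/3}=:\delta_J,
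$$
and $\delta_J\to0$ as $J\to\infty$. We work outside this event. A path that leaves $\Lambda^{j-1}$ but not $\Lambda^j$ by time $t$ visits one of $O(t^d)$ unit balls with centres $z\in\partial\Lambda^{j-1}$. For these centres, $h_z(0)\leq\exp(-c2^jJr)$ with probability tending to one by \eqref{eq:shape}. We apply Lemma \ref{lem:cross} with $\theta=1/2$ and $\lambda=b-j\sqrt J\sigma_t-1/t$. The paths that leave $\Lambda_*$ have probability at most $Ce^{-t/4}$, and $tb+r=o(t)$. For large $J$ and $t$ we conclude that
\begin{align*}
\sE_0[e^{-A_t};\zeta_\Lambda\leq t]&\leq Ce^{-t/4}+Ct^de^{-tb+\sqrt t}\sum_{j\geq1}e^{(j\sqrt J-c2^jJ)r}\\
&\leq\exp(-tb-c'Jr)
\end{align*}
outside an event of probability $\delta_J+o(1)$, where $c'>0$ does not depend on $J$.

Now fix $x\in\R$ and $\varepsilon\in(0,1)$, and let $J$ be large, with $c'J>x+1$. The last estimate, \eqref{eq:lower} and \eqref{eq:inside} imply
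$$
\BP(\Psi_J>x+\varepsilon)-\delta_J-o(1)\leq\BP\big(-\log u(t,0)>tb+xr\big)\leq\BP(\Psi_J>x-\varepsilon)+o(1).
$$
We let $t\to\infty$, use \eqref{eq:Psi}, and then let $\varepsilon\to0$ and $J\to\infty$. This proves the theorem.
\end{proof}

\end{document}
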